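\documentclass[12pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cut}{\mathfrak{c}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Pa}{\mathcal{P}}
\newcommand{\Bu}{\mathcal{B}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Pk}{\mathbb{P}^{(k)}_{\mathsf q}}
\DeclareMathOperator{\diam}{diam}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\numberwithin{equation}{section}
\title{\textbf{SHORTEST PATHS ALONG THE LOOPS\\ OF RANDOM PLANAR MAPS}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the dense phase of the $O(n)$ model on random planar maps, each side of a large loop is close to a stable looptree with parameter $\beta\in(1,2)$. We study the loop itself, which is a mating of two such looptrees, and measure the distance between two of its points by the length of the shortest path obtained by erasing cycles. First, we compute the exponent: for a loop of length $k$ these distances are of order $k^{1/(2\beta-1)}$, up to a slowly varying factor. Second, we prove that they have a scaling limit, without passing to subsequences. The limit is a universal random directed metric, determined by two independent stable excursions. The results cover the whole dense phase of the rigid $O(n)$ model on quadrangulations.
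\end{abstract}

\section{Introduction}

This paper determines the scaling limit of shortest paths along a large loop of a random planar map, when the self-contacts on both sides of the loop are taken into account.

\medskip
\noindent\textbf{Model and motivation.} Given face weights $\mathsf q$, let $F_k$ be the total Boltzmann weight of bipartite maps with a (possibly pinched) boundary of length $2k$, and let $\Pk$ be the associated law. Assume that $\mathsf q$ is non-generic critical with parameter $\alpha\in(1,3/2)$, which is the \emph{dense phase}. The only consequence of this that we need is \cite[Section 2.2]{Ri}:
\begin{equation}\label{Fk}
F_k=r^{-k}k^{-\alpha-1/2}\ell(k)\quad\text{for some $r>0$ and some slowly varying function $\ell$.}
\end{equation}
Put
\[\beta:=\frac1{\alpha-1/2}\in(1,2),\qquad \chi:=\frac1{2\beta-1}\in(1/3,1).\]
Richier \cite{Ri} proved that the boundary of a map with law $\Pk$ converges, at scale $k^{1/\beta+o(1)}$, to the $\beta$-stable looptree of Curien \& Kortchemski \cite{CK14}. This describes either contour of a large $O(n)$ loop, as conjectured in \cite{CK15}.

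A loop, however, has two contours, and touches itself along both. Take a ring of $2k$ quadrangles glued along opposite sides, and fill its two holes with independent maps of law $\Pk$. The resulting map is bipartite; colour its vertices black and white. The diagonals joining the black corners of the quadrangles of the ring form a closed path
\[\gamma_0,\gamma_1,\dots,\gamma_{2k}=\gamma_0,\]
with $\gamma_i$ on the inner contour for even $i$ and on the outer contour for odd $i$. For $i\le j$, let $D_k(i,j)$ be the smallest length of a path obtained from $(\gamma_i,\dots,\gamma_j)$ by successively erasing closed subpaths. Equivalently, it is the length of the shortest path from $\gamma_i$ to $\gamma_j$ that uses edges of this segment in chronological order. We have $D_k(i,j)\le D_k(i,u)+D_k(u,j)$ for $i\le u\le j$, so $D_k$ is a \emph{directed metric}. With contacts on one side only, such a distance is an explicit function of a random walk. With both sides, it is the solution of an optimization problem over all scales.

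\medskip
\noindent\textbf{Main results.} A path that has just entered a large cycle can no longer erase it, so a continuous limit is not to be expected. We use finite-dimensional distributions and \emph{epi-convergence}: $f_k\to f$ if $\liminf f_k(u_k)\ge f(u)$ whenever $u_k\to u$, and for every $u$ some sequence $u_k\to u$ has $f_k(u_k)\to f(u)$.

\begin{Th}\label{thLoop}
Let $\mathsf q$ be non-generic critical with parameter $\alpha\in(1,3/2)$. There is a slowly varying function $\Lambda$ such that
\[\Big(\frac{\Lambda(k)}{k^{1/(2\beta-1)}}\,D_k\big(\lfloor 2ks\rfloor,\lfloor 2kt\rfloor\big)\Big)_{0<s<t<1}\ \xrightarrow[k\to\infty]{(d)}\ \dd^{\rm exc}_\beta,\]
in the sense of finite-dimensional distributions and of epi-convergence. The law of $\dd^{\rm exc}_\beta$ depends only on $\beta$, and $0<\dd^{\rm exc}_\beta(s,t)<\infty$ a.s.\ for every $s<t$. The convergence is joint with that of the walks coding the two contours towards independent normalized $\beta$-stable excursions, and $\dd^{\rm exc}_\beta$ is a measurable function of these excursions.
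\end{Th}

We deduce this from a statement about infinite loops. Let $\mu$ be a law on $\{-1,0,1,\dots\}$ such that
\begin{equation}\label{mu}
\mu\text{ is centered and }k\mapsto\mu((k,\infty))\text{ is regularly varying with index }-\beta,
\end{equation}
and choose nondecreasing integers $x_N$ with $N\mu((x_N,\infty))\to1$. Let $(\xi_i)_{i\ge0}$ be i.i.d.\ with law $\mu$. The steps of even and odd index form two walks $L^0$ and $L^1$. After rescaling time by $N$ and space by $x_N$, they converge to a pair $Z$ of independent $\beta$-stable processes with no negative jumps. If $\xi_i\ge0$, we draw an \emph{arc} from $i$ to
\[\sigma(i):=\min\{j\in i+2\mathbb N:\ \xi_i+\xi_{i+2}+\dots+\xi_{j-2}=0\}.\]
A \emph{directed path} moves along edges $i\to i+1$, which cost $1$, and along arcs, which cost $0$. Let $D(i,j)$ be the least cost of a directed path from $i$ to $j\ge i$, and set
\[a_N:=\E D(0,2N),\qquad d_N(s,t):=a_N^{-1}D(\lfloor2Ns\rfloor,\lfloor2Nt\rfloor).\]

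\begin{Th}\label{thFree}
Under \eqref{mu}, $a_N$ is regularly varying with index $\chi=1/(2\beta-1)$. Jointly with the walks, $d_N$ converges in distribution on $\{0\le s<t\}$, in both senses above, to a limit $\dd_\beta$. For $s<t$, the variable $\dd_\beta(s,t)$ is a measurable function of the increments of $Z$ on $[s,t]$, and this function does not depend on $\mu$. It is a.s.\ positive, has finite moments of all orders, and is distributed as $(t-s)^\chi\dd_\beta(0,1)$.
\end{Th}

By \cite{DMS}, the pair $Z$ encodes an SLE$_{4\beta}$ curve on a Liouville quantum gravity (LQG) surface with parameter $2/\sqrt\beta$. Theorem \ref{thFree} thus equips these curves with a canonical directed metric, for all SLE parameters in $(4,8)$. No input from this theory is used in the proofs.

\medskip
\noindent\textbf{Applications to the rigid $O(n)$ loop model on quadrangulations.} In this model, disjoint loops cross quadrangles through opposite sides. Each loop has weight $n\in(0,2)$, each visited quadrangle has weight $h$, and each empty one has weight $g$. Sample a configuration on the sphere with a marked oriented edge crossed by a loop of length $2k$. Removing the ring of this loop leaves two independent decorated quadrangulations with a boundary. By the gasket decomposition \cite{BBG}, their boundaries are those of maps with law $\Pk$, for some $\mathsf q=\mathsf q(n;g,h)$. On the dense critical line $h=h_c(n;g)$, $0\le g<g^*(n)$, this sequence is non-generic critical with $\alpha=3/2-\arccos(n/2)/\pi$; see \cite{BBG}, \cite[Appendix]{Bu} and \cite[Section 1]{Ri}.

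\begin{Cor}\label{corOn}
On the dense critical line, the marked loop satisfies Theorem \ref{thLoop}, with exponent
\[\chi=\frac{\pi-\arccos(n/2)}{\pi+\arccos(n/2)}.\]
Moreover, the graph formed by the quadrangles of the loop has (undirected) diameter $O(k^\chi/\Lambda(k))$ in probability. As $\chi<1/\beta$, it collapses to a point at the scale where each contour converges to a looptree.
\end{Cor}

\noindent\textbf{Overview and comments.} The closest earlier work is on directed distances in decorated maps. Borga \& Gwynne \cite{BG} treated bipolar-oriented triangulations, conjectured the existence of directed LQG metrics, and proposed shortest paths along interfaces as a further problem. Borga, Gwynne \& Wang \cite{BGW} treated spanning trees. They found a $3/2$-stable Busemann function and the exponent $1/3$, which are the values of our formulas at $\beta=2$. Further bipolar models and tightness are studied in \cite{Bip}. As far as we know, these works leave the convergence of the distances themselves open. For the undirected metric of whole Fortuin--Kasteleyn maps, see \cite{OA}.

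Section \ref{sCode} codes the loop by two walks. Section \ref{sBus} shows that the Busemann function is a random walk of index $2-1/\beta$. The plan of constructing it from cut points and studying it through a one-step recursion is that of \cite{BG,BGW}. Our proof of independence and our analysis of the recursion are specific to the present setting. Section \ref{sEst} gives tightness. Sections \ref{sGeo} and \ref{sLim} prove uniqueness, which is the main difficulty. The idea of improving the optimal Lipschitz constant between two limits is due to Gwynne \& Miller \cite{GM}. We implement it through a Harnack-type inequality for the visits of a geodesic (Proposition \ref{key}), which comes from the heavy tail of the Busemann function.

We do not obtain the scaling limit of the undirected distance on the loop, for which $\chi$ is only an upper bound on the exponent. Nor do we determine $\Lambda$.

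\medskip
\noindent\textbf{Notation.} We write $\mathbb N=\{1,2,\dots\}$, and $c,C$ are positive constants that may change from line to line. We use freely Potter's bounds and the theorems of Karamata \cite{BGT}. The \emph{range} of a walk on an interval is the largest absolute value of a sum of consecutive steps in it.

\section{Structure of the loops}\label{sCode}

\subsection{Walks and non-crossing partitions}

Let $L$ be a walk with step law $\mu$ satisfying \eqref{mu}, and let $\tau_k$ be its hitting time of $-k$. Put $G(z):=\sum_j\mu(j)z^{j+1}$ and $\psi(s):=\E s^{\tau_1}$, so that $\psi=sG(\psi)$. The following estimates are standard, for $\lambda,y\ge0$ and large $N$:
\begin{gather}
\P\big(\min_{j\le N}L_j\le-\lambda x_N\big)\le Ce^{-\lambda},\qquad \P(\tau_k>N)\le Ck/x_N,\label{low}\\
\P\big(\max_{j\le N}|L_j|>y\big)\le CN\mu((y,\infty)),\qquad \P(L_N>y)\ge c\min\{1,N\mu((y,\infty))\}.\label{up}
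\end{gather}
They follow respectively from $\E e^{-L_1/x_N}\le1+C/N$, from $1-\psi(1-1/N)\asymp1/x_N$, from truncation, and from making one large step.

Write $i\sim j$ if $L_i=L_j=\min_{[i,j]}L$. This defines a non-crossing partition $\pi_N$ of $\{0,\dots,N\}$, whose \emph{arcs} join consecutive elements of a class. Nonnegative bridges of length $N$ are thereby in bijection with non-crossing partitions in which $0\sim N$. Say that an arc has \emph{degree} $j$ if it is the innermost arc above exactly $j$ of the intervals $[u,u+1]$. The step at the left end of such an arc is $j-1$, and the other steps of the bridge are $-1$. A step lying under no arc is \emph{exposed}, and $e(\pi)$ is the number of exposed steps.

\begin{Lem}\label{part}
The law of $\pi_N$ is invariant under $i\mapsto N-i$. There is a nondecreasing function $W$, with $W(k)\le C/(k\mu((k,\infty)))$ for $k\ge1$, such that
\[\P(\pi_N=\pi)=W(e(\pi))\,\P\big(\pi_N=\pi,\ \tau_{e(\pi)+1}=N+1\big).\]
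\end{Lem}

\begin{proof}
A path with partition $\pi$ is obtained from any arc-free path of $e(\pi)$ steps by inserting at its vertices the nonnegative bridges prescribed by $\pi$. Hence $\P(\pi_N=\pi)=w(\pi)p(e(\pi))$, where $w(\pi)$ is the probability of these bridges and $p(k)$ is the probability that $k$ steps create no arc. The weight $w(\pi)$ depends only on $N-e(\pi)$ and on the degrees of the arcs, which gives the symmetry.

Given $\pi_N=\pi$, we have $\tau_{e(\pi)+1}=N+1$ exactly when all exposed steps and the next step equal $-1$. So the identity holds with $W(k)=p(k)\mu(-1)^{-k-1}$. Multiplying it by $s^N$ and summing gives $(1-s)^{-1}=\sum_kW(k)\psi^{k+1}/s$, that is,
\[\sum_{k\ge0}W(k)z^k=\frac1{G(z)-z}=\frac1{1-z}\Big(1-\frac{1-G(z)}{1-z}\Big)^{-1}.\]
The last factor has nonnegative coefficients, so $W$ is nondecreasing. Taking $z=1-1/k$ gives the bound.
\end{proof}

\subsection{Distribution of the loop}

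\begin{Lem}\label{code}
Assume \eqref{Fk}. There is a law $\mu$ satisfying \eqref{mu}, with $\mu(0)>0$, such that $D_k$ has the law of $D$ restricted to $[0,2k]$ when both $L^0$ and $L^1$ are conditioned on $\tau_1=k+1$.
\end{Lem}

\begin{proof}
Number the black boundary corners of a map of perimeter $2k$ from $0$ to $k$, the last one being the first. Group the corners that lie at the same vertex. Cutting the map at these vertices is a bijection onto non-crossing partitions with $0\sim k$ in which each arc of degree $j$ carries a map of perimeter $2j$ whose black boundary corners lie at distinct vertices. Let $\kappa_j$ be the total weight of such maps, with $\kappa_0=1$; note that $\kappa_1>0$. A partition has weight $\prod\kappa_j$, the product being over its arcs. In particular its law does not depend on the orientation or on the starting corner.

Decomposing at the first arc gives $F(z)=\sum_j\kappa_j(zF(z))^j$, where $F(z):=\sum_kF_kz^k$. Therefore
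\[\mu(j-1):=\kappa_j(rF(r))^j/F(r),\qquad j\ge0,\]
is a probability measure. The bridge coding a given partition has probability $r^k\prod\kappa_j$. This identifies the law of each contour, and the two contours are independent.

It also shows that $\P(\tau_1=k+1)=r^kF_k/F(r)$. By \eqref{Fk}, $1-\psi(s)$ is regularly varying in $1-s$ with index $1/\beta$. Hence $G(\psi)-\psi=(1-s)\psi/s$ is regularly varying in $1-\psi$ with index $\beta$, and \eqref{mu} follows from \cite[Theorem 8.1.6]{BGT}.
\end{proof}

From now on, and until Section \ref{sFinite}, the steps are i.i.d.

\subsection{Cut times}

For $k\ge0$, let $T_k(i)$ be the first $j\ge i$ with the parity of $i$ such that $\xi_i+\xi_{i+2}+\dots+\xi_{j-2}=-k$. Thus $T_0(i)=i$. A directed path coming from before $t$ enters $[t,\infty)$ at a point $T_k(t+\iota)$ with $\iota\in\{0,1\}$; we call $k$ the \emph{index} of this entry. If it enters by an arc starting at $i$, then $k$ is the sum of the steps in $[i,t)$ having the parity of $i$.

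An even time $\cut>0$ is a \emph{cut time} if $\cut=T_k(0)$ and $\cut+1=T_{k'}(1)$ for some $k,k'$. No arc starting in $[0,\cut)$ then ends in $[\cut,\infty)$, so every directed path from the first set to the second passes through $\cut$. Cut times form a renewal process. By Kemperman's formula $\P(\tau_k=j)=\frac kj\P(L_j=-k)$,
\begin{equation}\label{ren}
\P(2j\text{ is a cut time})=\big(\E[L_j^-]/j\big)^2\sim c\,(x_j/j)^2 .
\end{equation}
The renewal function is therefore regularly varying with index $2/\beta-1\in(0,1)$, and there are infinitely many cut times. By the Dynkin--Lamperti theorem \cite[Section 8.6]{BGT}, the last cut time before $N$, divided by $N$, converges in law to a positive variable.

\section{The Busemann function}\label{sBus}

Define $B(i):=D(i,\cut)-D(0,\cut)$, for any cut time $\cut\ge i$. Then $B(i)-B(j)=D(i,N)-D(j,N)$ for large $N$. So the increments of $B$ after time $t$ depend only on $(\xi_i)_{i\ge t}$, and they are stationary. Moreover $B(i)=\min\{1+B(i+1),B(\sigma(i))\}$, the second term being absent if $\xi_i=-1$. Put
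\[S_k(i):=\frac{B(T_k(i))-B(i)}2,\qquad X_k(i):=S_k(i)-S_{k-1}(i),\qquad V(i):=\frac{1+B(i+1)-B(i)}2 .\]
These are integers, because arcs preserve parity, and $V\ge0$. Also $X_k\ge-1$, because $T_k$ is reached from $T_{k-1}$ by arcs and two edges. The recursion for $B$ reads as follows. If $\xi_i=j\ge0$, then $\sigma(i)=T_j(i+2)$. With $A:=S_j(i+2)+V(i+1)-1$, we get
\begin{equation}\label{rec1}
V(i)=A^-,\qquad X_1(i)=X_{j+1}(i+2)+A^+,\qquad X_k(i)=X_{j+k}(i+2)\quad(k\ge2).
\end{equation}
If $\xi_i=-1$, then
\begin{equation}\label{rec2}
V(i)=0,\qquad X_1(i)=V(i+1)-1,\qquad X_k(i)=X_{k-1}(i+2)\quad(k\ge2).
\end{equation}

\begin{Prop}\label{bus}
The variables $V(i)$, $(X_k(i))_{k\ge1}$ and $(X_k(i+1))_{k\ge1}$ are independent, and the $X_k$'s are i.i.d.\ copies of a centered variable $X\ge-1$. The tail $\P(X>y)$ is regularly varying with index $-(2-1/\beta)$, and $\P(V>y)\le C\,\P(X>y)$.
\end{Prop}

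\begin{proof}
\emph{Independence.} Fix $M$, and modify the recursion by truncating $X_1(i)$ and $V(i)$ at $M$. Feed it with independent inputs, the $X$'s having a law $p$ on $\{-1,\dots,M\}$ and $V$ a law $v$ on $\{0,\dots,M\}$. The map sending $(p,v)$ to the laws of $X_1(i)$ and $V(i)$ is continuous, so it has a fixed point by Brouwer's theorem.

For this fixed point, $(X_k(i))_{k\ge2}$ is i.i.d.\ and independent of $(X_1(i),V(i))$. On $\{V(i)=u\}$ with $u\ge1$, we have $X_1(i)=X_{j+1}(i+2)$, so that
\[\P(X_1(i)=y,\ V(i)=u)=p(y)v(u).\]
The same holds for $u=0$ by subtraction, since $X_1(i)$ has law $p$. The sequence $X(i+1)$ is not used at this step. Hence the product law is stationary for the truncated recursion.

Run this recursion from time $M$ down to $0$, starting from the product law. Suppose that $\cut\le M$ is a cut time. By backward induction on $i$, it produces the true values of $V(i)$ for $i<\cut$, and of $X_k(i)$ for $T_k(i)\le\cut$. Indeed, these quantities are computed from one another only, and they are at most $\cut$. Letting $M\to\infty$ proves independence. The bound on $V$ will follow from \eqref{rec2} and the regular variation of the tail of $X$.

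\smallskip
\emph{A functional equation.} For $|z|=1$, let $\widehat X(z):=\E z^X$ and $\widehat V(z):=\E z^V$. Put $\phi:=\sum_{j\ge0}\mu(j)\widehat X(z)^j$. Since $z^{A^+}+z^{-A^-}=z^A+1$, we have
\[\E[z^{A^+};\xi_i\ge0]=\phi\,\widehat V(z)/z+1-\widehat V(\bar z).\]
Inserting this in the expression of $\E z^{X_1(i)}$ given by \eqref{rec1} and \eqref{rec2} yields
\[z\,\widehat X(z)\,\widehat V(\bar z)=\widehat V(z)\,G(\widehat X(z)).\]
The zeros of $\widehat V$ on the circle have measure zero, and $|\widehat V(\bar z)|=|\widehat V(z)|$. By continuity,
\begin{equation}\label{mod}
|G(\widehat X(z))|=|\widehat X(z)|,\qquad |z|=1 .
\end{equation}

At a cut time $T_k(0)$ we have $S_k(0)<0$. Hence $X\not\equiv0$ and $\E X\le0$. Write $\widehat X(e^{it})=e^{-\zeta_t}$, where $\zeta_t\to0$ as $t\downarrow0$, $\zeta_t\ne0$ and $\operatorname{Re}\zeta_t\ge0$. By \eqref{mod}, $|\E e^{-\zeta_tL_N}|=1$ for every $N$. On the other hand, $\E e^{-\zeta L_N/x_N}\to e^{c\zeta^\beta}$ locally uniformly on $\{\operatorname{Re}\zeta\ge0\}$. Choosing $N$ with $x_N|\zeta_t|\to1$, we get $\cos(\beta\arg\zeta_t)\to0$. Thus
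\[\arg\big(1-\widehat X(e^{it})\big)\xrightarrow[t\downarrow0]{}\vartheta_0\in\{\pm\pi/(2\beta)\}.\]
If $\E X<0$, this limit would be $\pi/2$. So $X$ is centered.

\smallskip
\emph{The tail.} Consider
\[H(z):=\frac{z(\widehat X(z)-1)}{(1-z)^2}=\sum_{k\ge0}\E[(X-k)^+]\,z^k .\]
The coefficients form a convex sequence tending to $0$. By Fej\'er's theorem, $\operatorname{Re}H\ge H(0)/2>0$ on the closed unit disk minus $\{1\}$. So $\arg H$ is a bounded harmonic function. On the circle $H=(1-\widehat X)/|1-z|^2$, so its boundary value $\vartheta(t)$ is odd and tends to $\vartheta_0$ as $t\downarrow0$. Differentiating the Schwarz formula for $\log H$ gives, for $0<s<1$,
\[\frac{H'(s)}{H(s)}=\frac2\pi\int_0^\pi\frac{(1-s^2)\sin t}{|e^{it}-s|^4}\,\vartheta(t)\,dt\ \underset{s\uparrow1}{\sim}\ \frac{2\vartheta_0}{\pi(1-s)} .\]
Here we used that the kernel has mass $2/(1-s^2)$ and concentrates at $0$. As $H'\ge0$, we have $\vartheta_0=\pi/(2\beta)$. Hence $\widehat X(s)-1$ is regularly varying in $1-s$ with index $2-1/\beta$, and we conclude by \cite[Theorem 8.1.6]{BGT}.
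\end{proof}

Choose $y_K$ with $K\,\P(X>y_K)\to1$, and set $b_N:=y_{x_N}$. This sequence is regularly varying with index
\[\frac1\beta\cdot\frac1{2-1/\beta}=\chi .\]
The estimates \eqref{low} and \eqref{up} apply to the walk $S$, with $y_K$ in place of $x_N$.

\section{Estimates on distances and arcs}\label{sEst}

For an interval $I$, let $\diam I:=\max\{D(i,j):i\le j\text{ in }I\}$.

\begin{Lem}\label{mom}
For every $p\ge1$, we have $\|\diam[0,N]\|_p\le C_pb_N$. The sequence $b_N/D(0,2N)$ is tight. In particular, $a_N\asymp b_N$.
\end{Lem}

\begin{proof}
The distance $D(0,2j+1)$ is determined by the partitions $\pi_j$ of the two walks. Let $k_N$ be the larger of $-\min_{[0,N]}L^0$ and $-\min_{[0,N]}L^1$. If $2j+2\le2N$ is a cut time, then
\[D(0,2j+1)\le D(0,2j+2)\le2\max_{k\le k_N}(-S_k(0)).\]
Applying Lemma \ref{part} to both walks, we obtain
\[\sum_{j<N}\E D(0,2j+1)^p\le\E\Big[\big(2\max_{k\le k_N}(-S_k(0))\big)^p\,W(k_N)^2\,\#\{\text{cut times}\le2N\}\Big].\]
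By \eqref{low} for $L^0$, $L^1$ and $S$, the variables $\max_{k\le k_N}(-S_k(0))/b_N$ and $W(k_N)x_N/N$ are bounded in every $L^q$. By \eqref{ren} and the renewal property, the number of cut times has $L^2$ norm $O(x_N^2/N)$. So the sum is $O(Nb_N^p)$ by H\"older's inequality.

Since $D(0,i+1)\le D(0,i)+1$, it follows that $\sum_{i\le N}\E D(0,i)^p\le CNb_N^p$. Averaging $D(0,N)\le D(0,i)+D(i,N)$ over $i$ gives $\|D(0,N)\|_p\le Cb_N$. Finally, every interval is a union of dyadic intervals, at most two of each size. For $p>1/\chi$ this gives
\[\|\diam[0,N]\|_p\le C\sum_{2^h\le N}(N2^{-h})^{1/p}b_{2^h}\le Cb_N .\]

For the lower bound, let $T_{k'}(0)$ be the last cut time before $2N$. Then $D(0,2N)\ge2\max_{k\le k'}(-S_k(0))$. With probability close to $1$, this cut time exceeds $\delta N$, and hence $k'\ge\delta'x_N$, for suitably small $\delta,\delta'>0$. Conclude by the invariance principle for $S$.
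\end{proof}

Let $\omega_N(\delta)$ be the largest value of $d_N(s,t)$ with $t-s\le\delta$, where $s,t$ lie in a given bounded interval. By Lemma \ref{mom} and a union bound, $\omega_N(\delta)\to0$ in every $L^p$ as $N\to\infty$ and then $\delta\to0$.

Call an arc \emph{$\eta$-long} if its length is at least $\eta N$.

\begin{Lem}\label{arcs}
Fix $\eta,T>0$. As $N\to\infty$ and then $\delta\to0$:
\begin{enumerate}
\item[(i)] the probability that an $\eta$-long arc ends at some time $j\le TN$ and another one starts in $[j,j+\delta N]$ tends to $0$;
\item[(ii)] for fixed $0\le s<t$, the oscillation of $d_N$ on the $\delta$-neighbourhood of $(s,t)$ tends to $0$ in probability.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $I$ be an interval of length $h\le\eta N/2$. If an $\eta$-long arc starts in $I$, then one of the walks stays above its minimum over $I$ for $\eta N/5$ further steps. Its height above this minimum at the end of $I$ has mean $O(x_h)$. By \eqref{low}, the event has probability $O(x_h/x_N)$. By the symmetry in Lemma \ref{part}, the same bound holds for arcs that end in $I$.

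In (i), suppose that the second arc starts at $i$, and let $h$ be the least power of $2$ with $h\ge i-j+1$. Then $[j,i]$ contains a multiple $u$ of $\lceil h/2\rceil$. The events that an $\eta$-long arc ends in $[u-h,u]$ and that one starts in $[u,u+h]$ are independent. So the probability in (i) is at most $C\sum_h(N/h)(x_h/x_N)^2$, the sum being over dyadic $h\le4\delta N$. This tends to $0$ because $2/\beta>1$.

For (ii), let $[s_-,s_+]$ and $[t_-,t_+]$ be the two neighbourhoods. On their product,
\[d_N(s_-,t_+)-2\omega_N(2\delta)\le d_N\le d_N(s_+,t_-)+2\omega_N(2\delta).\]
With high probability, no $\eta$-long arc has an endpoint in either neighbourhood. A geodesic from $s_-$ to $t_+$ then visits $[s_+,s_++\eta]$ and $[t_--\eta,t_-]$. So $d_N(s_+,t_-)\le d_N(s_-,t_+)+2\omega_N(\eta)$, and $\eta$ is arbitrary.
\end{proof}

The next lemma is a version of Kortchemski's convergence of stable laminations \cite{Ko}, and we follow his argument.

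\begin{Lem}\label{match}
Suppose that two sequences of walks, after rescaling, converge a.s.\ to the same spectrally positive $\beta$-stable process $Y$. Then a.s.\ every limit $(s,t)$, with $s<t<\infty$, of rescaled arcs of the first sequence along a subsequence is a limit of rescaled arcs of the second.
\end{Lem}

\begin{proof}
For a jump time $u$, let $\varrho(u):=\inf\{v>u:Y_v<Y_{u-}\}$. We use the following almost sure properties \cite{Be,Ko}.
\begin{itemize}
\item At each jump time $u$, the process takes values below $Y_{u-}$ just before $u$, and values below $Y_u$ just after $u$. Moreover $\inf_{[u,v]}Y>Y_{u-}$ for $v<\varrho(u)$.
\item The process takes negative values just after $0$, and its local minima have distinct values.
\item For rational $q$, the function $f_q(v):=\inf_{[v,q]}Y$ increases only by jumps.
\end{itemize}
By the first property, each pair $(u,\varrho(u))$ is a limit of arcs of either sequence. It suffices to show that $(s,t)$ lies in the closure of these pairs.

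The first property also forces $Y_{s-}=Y_t=\inf_{[s,t]}Y=:y$, and $t=\varrho(s)$ if $s$ is a jump time. Otherwise, pick a rational $q\in(s,t)$. The jump times $u$ of $f_q$ are jump times of $Y$, with $Y_{u-}=f_q(u-)$. If $Y>y$ on $(s,t)$, they accumulate at $s$ from the right, and $\varrho(u)\to t$ along them. If not, $y$ is a local minimum, so neither $s$ nor $t$ is the time of a local minimum. The jump times of $f_q$ then accumulate at $s$ from the left, and again $\varrho(u)\to t$.
\end{proof}

\section{Visits of the geodesic}\label{sGeo}

\subsection{Coupled approximations}

We compare discrete models by building them on the same process $Z$. Suppose that $2^h$ divides $N$, and let the time $u\in\mathbb R_+$ correspond to the index $2Nu$. Given $Z$, sample the steps in the different dyadic intervals of length $2^{-h}$ independently, by applying one kernel to the increments of $Z$ on each interval, in such a way that the steps are i.i.d.\ with law $\mu$. We call this an \emph{approximation} of size $N$. By Skorokhod's theorem and a diagonal argument, there are $h_N\to\infty$ and approximations of size $2^{h_N}\lfloor N2^{-h_N}\rfloor\sim N$ whose rescaled walks converge in probability to $Z$.

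Consider two such sequences of approximations, indexed by $l$ and conditionally independent given $Z$. Their sizes $N,N'$ tend to infinity, and their step laws $\mu,\mu'$ may differ. Primes refer to the second system, and all limits are as $l\to\infty$. The dyadic intervals of the coarser of the two meshes are called \emph{fine intervals}. The data of both systems in the different fine intervals are i.i.d.

Let $\F_t$ be generated by $(\xi_i)_{i<t}$ and by the steps of the second system in the fine intervals completed by the index $t$. Then $(\xi_i)_{i\ge t}$ is independent of $\F_t$.

Let $\eps=\eps_l$ be a power of $2$ that tends to $0$ slowly. By this we mean that finitely many statements valid for fixed $\eps$ are made to hold along $\eps_l$ by a diagonal choice. One of them is $b_{\eps N}/b_N\sim\eps^\chi$. Put
\[m:=2N\eps,\qquad x:=x_m,\qquad b:=b_m .\]
We use two subdivisions of the time axis of the first system.
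\begin{itemize}
\item The \emph{blocks} are the intervals $[im,(i+1)m]$.
\item The \emph{cells} are the intervals $[t_r,\bar t_r]$, where $t_0=0$, $\bar t_r$ is the first $t\ge t_r$ with $\xi_t>x$, and $t_{r+1}=\bar t_r+1$.
\end{itemize}
The length of a cell is geometric with mean asymptotic to $m$.

\subsection{A Harnack-type inequality}

Let $\Gamma$ be the directed path from $0$ that moves from $i$ to $\sigma(i)$ if $B(\sigma(i))=B(i)$, and to $i+1$ otherwise. Each of its finite segments is a geodesic.

Let $\Pa_t(\iota,k)\in[0,\infty]$ be the least cost of a path from $0$ that enters $[t,\infty)$ at $T_k(t+\iota)$, and stops there. This is $\F_t$-measurable. Put $\Bu_t(\iota,k):=B(T_k(t+\iota))-B(t)$, so that
\[\Bu_t(0,k)=2S_k(t),\qquad \Bu_t(1,k)=2V(t)-1+2S_k(t+1).\]
These two functions are independent of each other and of $\F_t$. Moreover,
\begin{equation}\label{entry}
B(0)-B(t)=\min(\Pa_t+\Bu_t)\le D(0,t),
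\end{equation}
and the minimum is attained at the entry of $\Gamma$.

The next result says that visits of $\Gamma$ to arbitrary cells are controlled by its visits to blocks of any prescribed type, provided that this type has positive probability. Fix $\eta,\delta\in(0,1)$, and consider the following data.
\begin{itemize}
\item Weights $w_r\ge0$ that are $\F_{\bar t_r}$-measurable and satisfy $\E[w_r^p\mid\F_{t_r}]\le C_p$ for all $p$.
\item An event $E_0$ of probability at least $\eta$, depending on the steps of both systems in the first block. Let $E_i$ be its shift to block $i$, and put
\[\Hh_i:=E_i\cap\{\Gamma\text{ visits }[(i+1-\delta)m,(i+1)m]\}.\]
\item An adapted process $\varphi$ with values in $[0,1]$, vanishing after $TN$, whose Lipschitz constant is bounded by a deterministic $O(1/N)$.
\end{itemize}

\begin{Prop}\label{key}
There is a constant $C$, depending only on $\mu$, $\eta$, $\delta$ and $(C_p)$, such that
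\[\E\sum_r\varphi(t_r)\,w_r\,\one\{\Gamma\text{ visits cell }r\}\le C\,\E\sum_{i\le(T+2)N/m}\big(\varphi(im)+o(1)\big)\one_{\Hh_i}+o(1).\]
\end{Prop}

\begin{proof}
Fix $r$ and write $t=t_r$, $\bar t=\bar t_r$. The \emph{level} of the cell is the least $j\ge0$ such that $w_r\le2^j$ and both walks have range less than $2^jx$ on $[t,\bar t\,)$. The steps there are at most $x$, and $\E e^{\pm(\xi_0\wedge x)/x}\le1+C/m$. Hence
\begin{equation}\label{level}
\P(\text{level}\ge j\mid\F_t)\le C2^{-pj}\qquad\text{for every }p.
\end{equation}
Fix $j$, and put
\[K:=2^jx,\qquad \theta(u):=\min\{1,K\,\P(X>u)\},\qquad \Pa_*:=\min_{\iota,\ k<K}\Pa_t(\iota,k).\]
For a copy $S$ of the Busemann walk independent of $\F_t$, define
\begin{equation}\label{R}
R_\iota:=\sup_{k\ge K}\big(\Pa_*-\Pa_t(\iota,k)-2(S_k-S_K)\big),\qquad Q:=\prod_{\iota=0,1}\E[\theta(R_\iota^+)\mid\F_t].
\end{equation}
Thus $R_\iota$ is the height that the Busemann function must have at index $K$ for the distant entries not to be preferred. We bound the probability of a visit from above by $Q$, and that of a later event $\Hh_i$ from below by $Q$.

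\smallskip
\emph{Step 1. On the event that the level is $j$,}
\begin{equation}\label{step1}
\P(\Gamma\text{ visits cell }r\mid\F_{\bar t})\le CQ .
\end{equation}
Write $T_K(t+\iota)=T_{K_\iota}(\bar t+\bar\iota)$, where $\bar\iota\in\{0,1\}$ and $1\le K_\iota<2K$ are $\F_{\bar t}$-measurable. The step $\xi_{\bar t}$ is conditioned to exceed $x$. By \eqref{rec1} and Proposition \ref{bus} at time $\bar t+1$,
\[\Bu_{\bar t}(0,k)=2A^+\one_{k\ge1}+2S^0_k,\qquad \Bu_{\bar t}(1,k)=2A^--1+2S^1_k ,\]
where $A,S^0,S^1$ are independent and $S^0,S^1$ are copies of $S$. By \eqref{up} and $\E[\xi_0\mid\xi_0>x]\le Cx$, we have $\P(|A|>u)\le C\theta(u)$. Put
\[M:=\max_\iota\max_{k\le K_\iota}(-S^{\bar\iota}_k),\qquad O_\iota:=2A_{\bar\iota}+2S^{\bar\iota}_{K_\iota}+2M+1,\]
where $A_0=A^+$ and $A_1=A^-$.

Suppose that $\Gamma$ enters $[t,\infty)$ at a point $e\le\bar t$. This entry has index less than $K$, so $B(0)\ge\Pa_*+B(e)$. The path then enters $[\bar t,\infty)$ on some side $\bar\iota$ with index at most $K_\iota$. As $B$ is nonincreasing along $\Gamma$, we get $B(e)\ge B(\bar t)-2M-1$. Hence $B(T_K(t+\iota))-B(e)\le O_\iota$ for both values of $\iota$. Since $B(0)\le\Pa_t(\iota,k)+B(T_k(t+\iota))$ for all $k$, it follows that
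\[R_0\le O_0\quad\text{and}\quad R_1\le O_1 ,\]
where $R_\iota$ is built as in \eqref{R} from the increments of $S^{\bar\iota}$ after $K_\iota$. The variables $R_0$, $R_1$ and $(O_0,O_1)$ are independent. It is therefore enough to prove that
\[\P(O_0\ge u_0,\ O_1\ge u_1)\le C\theta(u_0)\theta(u_1),\qquad u_0,u_1\ge0 .\]
If $u_\iota\le2$, then $\theta(u_\iota)=1$, and we drop the corresponding constraint. Otherwise one of $A_{\bar\iota}$, $S^{\bar\iota}_{K_\iota}$, $M$ is at least $u_\iota/12$. Each of these three events has probability at most $C\theta(u_\iota)$. It remains to inspect the pairs.
\begin{itemize}
\item The variables $A^+$ and $A^-$ cannot both be positive.
\item The variable $A$ is independent of the walks, and the two walks are independent.
\item The value $S^{\bar\iota}_{K_\iota}$ is increasing in the increments and $M$ is decreasing. Their upper tails are negatively correlated by Harris' inequality.
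\item By \eqref{low}, $\P(M\ge u/12)\le C\theta(u)^2$.
\end{itemize}
This proves \eqref{step1}.

\smallskip
\emph{Step 2. Forcing a visit to a later block.} Choose $\rho\in(0,1/2)$ so that the following holds in a block with probability at least $1-\eta/2$:
\begin{quote}
$(*)$\quad Each walk has range at most $x/\rho$, and during the last $\delta m$ units of time it takes a value more than $\rho x$ below its final value.
\end{quote}
Put $k_0:=\lceil\rho x\rceil$. Under $(*)$, a path that enters the future of the block with index less than $k_0$ comes from the last $\delta m$ units of time.

Let $s_1$ be the first multiple of $m$ strictly after $t$. Put $J:=C_14^j$, $s:=s_1+Jm=im$ and $s':=s+m$. Let $\mathcal G$ be the event that:
\begin{enumerate}
\item[(a)] on $[t,s_1)$ no step exceeds $x$, and both walks have range at most $C_0x$;
\item[(b)] on $[s_1,s)$ each walk goes below $-x_{Jm}$, ends above $x_{Jm}$, and has range at most $6x_{Jm}$;
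\item[(c)] $E_i$ and $(*)$ hold in the block $[s,s']$;
\item[(d)] $\diam[t,s']\le\Theta:=C_2Jb$.
\end{enumerate}
Take $C_0$ large, and then $C_1\in\mathbb N$ so large that $x_{Jm}\ge K+C_0x+2x/\rho$. This is possible because $1/\beta>1/2$. Given $\F_t$, the events (a), (b), (c) are independent, and their probabilities are bounded below uniformly in $j$. For (b) this follows from the invariance principle. By Lemma \ref{mom}, we get $\P(\mathcal G\mid\F_t)\ge c$ for $C_2$ large.

Condition on $\F_{s'}$ and on $\mathcal G$. Let $\Delta_\iota$ be the sum of the steps in $[t,s')$ having the parity of $t+\iota$. Then $\Delta_\iota\ge k_0$. Let $K'=O(Jx)$ bound $K+\Delta_\iota$ and the ranges on $[t,s')$. Write $\Bu^\iota$ for the side of $\Bu_{s'}$ that has the parity of $t+\iota$, and put
\[Y_\iota:=\Bu^\iota(k_0),\qquad M_\iota:=\max_{k_0\le k\le K'}\big(Y_\iota-\Bu^\iota(k)\big).\]
Build $R_\iota$ as in \eqref{R}, now from the increments of $\Bu^\iota$ after $K+\Delta_\iota$. We claim that $\Hh_i$ holds if
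\begin{equation}\label{valley}
Y_\iota>\Theta+M_\iota+R_\iota^+\qquad\text{for }\iota=0,1 .
\end{equation}
Indeed, consider a path from $0$ that enters $[s',\infty)$ on side $\iota$ with index $k\ge k_0$.
\begin{itemize}
\item If it visits $[t,s')$, then its cost is at least $D(0,s')-\Theta$. Also $k\le K'$, so $\Bu^\iota(k)\ge Y_\iota-M_\iota>\Theta$.
\item Otherwise it jumps over $[t,s')$. By (b), its entry at time $t$ has index $k-\Delta_\iota\ge K$. Its cost plus $\Bu^\iota(k)$ is then at least $\Pa_*-R_\iota+Y_\iota-M_\iota>\Pa_*+\Theta$. Furthermore $\Pa_*+\Theta\ge D(0,s')$, because by (b) all entries at time $t$ of index less than $K$ lie before $s'$.
\end{itemize}
In both cases the cost plus $\Bu^\iota(k)$ exceeds $D(0,s')$. By \eqref{entry}, $\Gamma$ enters with index less than $k_0$. The claim now follows from $(*)$.

The two sides are independent, and $Y_\iota$ is independent of $(M_\iota,R_\iota)$. By \eqref{up} and Potter's bounds,
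\[\P(Y_\iota>2\Theta+u)\ge cJ^{-3}\theta(u),\qquad u\ge0 .\]
By \eqref{low}, $\P(M_\iota\le\Theta)\ge1/2$ if $C_2$ is large. Both $\one\{M_\iota\le\Theta\}$ and $\theta(R_\iota^+)$ are increasing in the increments. By Harris' inequality, \eqref{valley} has probability at least $cJ^{-6}Q$. Thus
\begin{equation}\label{step2}
\P(\mathcal G\cap\Hh_i\mid\F_t)\ge cJ^{-6}Q .
\end{equation}

\smallskip
\emph{Step 3. Summation.} By \eqref{level}, the levels with $(J+2)m>N$ contribute $o(1)$ in total. For any other level $j$, combine \eqref{level}, \eqref{step1} and \eqref{step2}. The contribution of cell $r$ is at most
\[C2^{(13-p)j}\,\E[\varphi(t_r)\one_{\mathcal G\cap\Hh_i}].\]
On $\mathcal G$, cell $r$ is the last one that starts before $s_1$, so the pair $(i,j)$ determines $r$. Finally, $\varphi(t_r)\le\varphi(im)+O(Jm/N)$. Summing over $r$ and $j$ with $p=20$ completes the proof.
\end{proof}

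\subsection{Bottlenecks}

Write $d_l,d'_l$ for the rescaled distances of the two systems. From now on, time is rescaled too, so that blocks have length $\eps$.

\begin{Lem}\label{neck}
There are $\eta_0>0$ and a dyadic $u_0\in(1/2,3/4)$ such that, for large $l$, the following event $\mathcal N$, which depends only on the first block, has probability at least $\eta_0$. In each system, there is a time $\cut\in[\eps/2,u_0\eps]$ such that no arc starting before $\cut$ ends in $[\cut,\eps]$, whatever steps are placed before the block. Moreover,
\[\Delta:=d_l(0,\eps)-d_l(0,u_0\eps)\ge\eta_0\eps^\chi,\qquad \Delta':=d'_l(0,\eps)-d'_l(0,u_0\eps)\ge\eta_0\eps^\chi .\]
\end{Lem}

\begin{proof}
Consider first the second half of the block, in either system. By Lemma \ref{mom} and the Dynkin--Lamperti theorem, we can choose $u_0$, then small $\eta_1\in(0,1)$ and large $R$, so that the following three properties hold together with probability at least $3/4$.
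\begin{itemize}
\item $d_l(\eps/2,\eps)-d_l(\eps/2,u_0\eps)\ge\eta_1\eps^\chi$.
\item The steps after $\eps/2$ have a cut time $\cut\le u_0\eps$ at which both walks have decreased by more than $\eta_1x$.
\item Both walks have range less than $Rx$.
\end{itemize}
In the first half, require that each walk makes a step larger than $(R+1)x$, and that its range from this step to $\eps/2$, the step excluded, is less than $\eta_1x$. This is implied by an open condition on $Z$, whose probability is positive and, by scaling, independent of $\eps$. So it holds in both systems at once with probability bounded below.

An arc from before $\eps/2$ then enters $[\eps/2,\infty)$ with index less than $\eta_1x$ or more than $Rx$. It therefore ends before $\cut$ or after $\eps$. The two halves are independent, and the lemma follows.
\end{proof}

On $\mathcal N$, all paths from before the block to $[u_0\eps,\eps]$ pass through $\cut$. Therefore, in both systems,
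\begin{equation}\label{add}
d_l(p,u)-d_l(p,u_0\eps)=d_l(0,u)-d_l(0,u_0\eps),\qquad p\le0,\quad u_0\eps\le u\le\eps .
\end{equation}
We apply this identity to shifted blocks, for which earlier times $p$ exist.

\section{Scaling limits of the loops}\label{sLim}

By Lemma \ref{mom}, we may pass to a subsequence along which $(d_l,d'_l)$ converges in law at all pairs of dyadic times. Let $(d,d')$ be the limit. It is invariant under dyadic shifts. Its entries are a.s.\ positive and finite, and $\E d(0,1)=\E d'(0,1)=1$.

\begin{Prop}\label{uniq}
Almost surely, $d=d'$.
\end{Prop}

\subsection{A comparison lemma}

Let $\Gamma_l$ be the rescaled geodesic of the first system. Let $\lambda_l$ be the measure that gives mass $1/a_N$ to the starting point of each of its edges. We extract further subsequences and use Skorokhod's representation. We may then assume that the following objects converge a.s.: the distances at dyadic times, the moduli $\omega_N$ and $\omega'_{N'}$ at dyadic arguments, the closed sets $\Gamma_l\to\Gamma_\infty$, the measures $\lambda_l\to\lambda$, and the other measures introduced below.

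The limiting moduli $\omega,\omega'$ vanish at $0+$. Hence $\lambda$ has no atoms, and it is carried by $\Gamma_\infty$. By Lemma \ref{arcs}(i), $\Gamma_\infty$ has no isolated point in $(0,\infty)$.

We have $d(0,t)\le d(0,s)+\omega(t-s)$ for $s<t$. So $d(0,\cdot)$ has one-sided limits everywhere, and we let $f$ be its right-continuous version. This function has countably many discontinuities. By Lemma \ref{arcs}(ii), none of them is dyadic. If $t_l\to t$ and $f$ is continuous at $t$, then $d_l(0,t_l)\to f(t)$. Define $f'$ in the same way from $d'$. Let $\Gamma^\circ$ be the set of points of $\Gamma_\infty$ at which $f$ and $f'$ are both continuous. It contains $0$, and
\begin{equation}\label{geo}
f(t)-f(s)=\lambda([s,t]),\qquad s<t\text{ in }\Gamma^\circ .
\end{equation}
Let $\Psi(u):=u^+-\arctan(u^+)$. This function is of class $C^1$, and $0\le\Psi'\le1$.

\begin{Lem}\label{comp}
Let $c_0\ge0$ and $U:=f'-c_0f$. Let $\nu,\kappa$ be random measures without atoms, carried by $\Gamma_\infty$, with locally finite expectations. Assume that
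\begin{enumerate}
\item[(i)] $U(t)-U(s)\le(\nu-\kappa)([s,t])$ for all $s<t$ in $\Gamma^\circ$;
\item[(ii)] $\E\int_0^T\Psi'(U)\,d\nu\le\E\int_0^T\Psi'(U)\,d\kappa$ for all $T$.
\end{enumerate}
Then $d'\le c_0d$ a.s.
\end{Lem}

\begin{proof}
By (i), the function $U(t)-(\nu-\kappa)([0,t])$ is nonincreasing on $\Gamma^\circ$. Extend it to a nonincreasing function $v$ on $\mathbb R_+$, and put $\bar U(t):=v(t)+(\nu-\kappa)([0,t])$. Then $\bar U=U$ on $\Gamma^\circ$, which carries $\nu+\kappa$. The chain rule for functions of bounded variation gives
\[\Psi(\bar U(T))\le\int_0^T\Psi'(U)\,d(\nu-\kappa).\]
By (ii), $\bar U(T)\le0$ a.s.\ for each $T$. Since $\bar U$ has no upward jumps, a.s.\ $U\le0$ on $\Gamma^\circ$.

Suppose now that $\P(U(t)>0)>0$ for some dyadic $t$. By Lemma \ref{arcs}(ii), there are $\eta,\delta>0$ such that, with probability at least $\eta$ for large $l$,
\[d'_l(0,\cdot)-c_0d_l(0,\cdot)>\eta\quad\text{on }[t-2\delta,t].\]
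Choose $\rho$ small so that, with probability at least $\eta/2$, the following also hold:
\begin{itemize}
\item $D(0,2Nt)\le b_N/\rho$;
\item both walks have range at most $x_N/\rho$ on $[0,t]$;
\item both take a value more than $\rho x_N$ below their final one during $[t-\delta,t]$.
\end{itemize}
All these events belong to $\F_{2Nt}$. Independently of them, with probability bounded below, we have $\Bu_{2Nt}(\iota,k)>b_N/\rho$ for both $\iota$ and all $k\in[\rho x_N,x_N/\rho]$. By \eqref{entry}, $\Gamma_l$ then visits $[t-\delta,t]$.

So, with positive probability, $\Gamma_\infty$ meets $[t-\delta,t]$ and $U\ge\eta$ at the common continuity points of $f$ and $f'$ in $(t-2\delta,t]$. The time $t$ is such a point, and $\Gamma_\infty$ has no isolated point. Hence $\Gamma^\circ$ meets $(t-2\delta,t]$, which is a contradiction. Thus $d'(0,t)\le c_0d(0,t)$, and shift invariance concludes.
\end{proof}

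We explain how Proposition \ref{key} provides condition (ii). Take $E_0\subset\mathcal N$ such that the last window $[(1-\delta)\eps,\eps]$ has $d_l$-diameter at most $\eta_0\eps^\chi/2$, with $\delta<1/4$. Define
\[\nu_l:=\eps^\chi\sum_rw_r\one\{\Gamma\text{ visits cell }r\}\,\delta_{t_r/2N},\qquad \kappa_l:=\eps^\chi\sum_i\one_{\Hh_i}\,\delta_{i\eps}.\]
On $\Hh_i$, the geodesic passes through the bottleneck and the last window of block $i$. So its length in this block is at least $\eta_0\eps^\chi/2$. Hence the masses of $\kappa_l$ on compact sets are bounded in $L^2$, and $\kappa_l$ converges along a subsequence to some $\kappa_\infty\le(2/\eta_0)\lambda$. By Proposition \ref{key}, $\nu_l$ has bounded expectations on compact sets. We may thus assume that it converges to some $\nu_\infty$, which is carried by $\Gamma_\infty$.

For $\zeta>0$, apply Proposition \ref{key} to
\[\varphi(u):=\frac1\zeta\int_{u-2\zeta}^{u-\zeta}\Psi'\big(d'_l(0,v)-c_0d_l(0,v)\big)\one_{[0,T]}(v)\,dv .\]
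This process is adapted for large $l$, and it converges uniformly. Let $l\to\infty$, using Fatou's lemma on the left and uniform integrability on the right. Then let $\zeta\to0$. We obtain
\begin{equation}\label{harn}
\E\int_{(0,T]}\Psi'(U(u-))\,\nu_\infty(du)\le C\,\E\int_0^T\Psi'(U)\,d\kappa_\infty ,
\end{equation}
where $C$ does not depend on $c_0$ or $T$.

\subsection{Uniqueness of the limit}

\begin{proof}[Proof of Proposition \ref{uniq}.]
In both steps below, $s<t$ are points of $\Gamma^\circ$. We take dyadic times $s_1\le s$ and $t_1>t$ within $\zeta/2$ of them, with $s_1<s$ unless $s=0$. For large $l$, the path $\Gamma_l$ visits $[s_1,s_1+\zeta]$ and $[t_1-\zeta,t_1]$. We bound $f'(t)-f'(s)$ by using $d'(0,t_1)-d'(0,s_1)\le d'(s_1,t_1)$ and letting $\zeta\to0$.

\smallskip
\emph{Step 1. There is a constant $C$ such that $d'\le Cd$.} Let $\eps^\chi w_r$ be the $d'_l$-diameter of the union of the fine intervals contained in cell $r$. These weights satisfy the assumptions of Proposition \ref{key}, by Lemma \ref{mom} and the geometric tail of the length of a cell. Take for $E_0$ the event $\mathcal N$ together with the bound on the last window. Its probability is at least $\eta_0/2$ if $\delta$ is small.

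We copy $\Gamma_l$ in the second system. Fix $\eps$ and $\eta$ for the moment. Consecutive visited cells are linked by an edge or an arc. Among these links, keep the $\eta$-long arcs. By Lemma \ref{match}, replace each of them by an arc of the second system whose endpoints are within $o(1)$. By Lemma \ref{arcs}(i), with high probability the new arcs occur in the same order and do not overlap.

Each time interval between them is covered by visited cells and by intervals of length at most $\eta+o(1)$. The number of these pieces is tight, as is the number of cells. Cross each piece by a geodesic of the second system. The cost not accounted for by the weights $w_r$ tends to $0$ as $l\to\infty$ and then $\eta\to0$.

By the slow choice of $\eps_l$, we thus obtain a path in the second system whose cost in any interval $I$ is at most $\nu_l(I^+)+o(1)$. Here $I^+$ is an $o(1)$-neighbourhood of $I$. Divide $[s_1,t_1]$ into intervals $I$ of length at most $\zeta$. In each of them, replace the path by a geodesic between its first and last points. In the limit,
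\[d'(s_1,t_1)\le\sum_I\min\{\nu_\infty(\bar I),\omega'(\zeta)\}+2\omega'(\zeta).\]
The atoms of $\nu_\infty$ contribute at most $2\sum_u\min\{\nu_\infty(\{u\}),\omega'(\zeta)\}$, which tends to $0$ with $\zeta$. Hence $f'(t)-f'(s)\le\nu([s,t])$, where $\nu$ is the non-atomic part of $\nu_\infty$.

By \eqref{geo} and \eqref{harn}, Lemma \ref{comp} applies with $c_0=2C/\eta_0$ and $\kappa=c_0\lambda$. This proves Step 1.

\smallskip
\emph{Step 2. The optimal constants are inverses of each other.} By Step 1 and symmetry, there are least constants $C_*,C'_*\in(0,\infty)$ such that $d'\le C_*d$ and $d\le C'_*d'$ a.s. Clearly $C_*C'_*\ge1$. Suppose that $C_*C'_*>1$.

Choose $\eps_l$ so slowly that, with high probability, both inequalities hold for $d_l,d'_l$ up to an error $\eps^2$, at all pairs of multiples of $\eps^2$ in $[0,1/\eps]$. On $\mathcal N$,
\[C'_*(C_*\Delta-\Delta')+(C'_*\Delta'-\Delta)=(C_*C'_*-1)\Delta\ge c\,\eps^\chi .\]
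Pass to a subsequence, and exchange the two systems if necessary. There is then $\eta>0$ such that $\mathcal N\cap\{\Delta'\le C_*\Delta-4\eta\eps^\chi\}$ has probability at least $\eta_0/2$.

By Lemmas \ref{mom} and \ref{arcs}(ii) at scale $\eps$, we can choose a dyadic $\delta$ such that the following event $E_0$ has probability at least $\eta_0/4$. The event $\mathcal N$ holds, the last window has $d_l$-diameter at most $\eps^\chi\min\{\eta_0/2,\eta/C_*\}$, and
\begin{equation}\label{def}
d'_l(0,(1-\delta)\eps)-d'_l(0,u_0\eps)\le C_*\Delta-3\eta\eps^\chi .
\end{equation}

Let $i_1<\dots<i_q$ be the blocks contained in $[s_1+\zeta,t_1-\zeta]$ for which $\Hh_i$ holds. Put $p_0:=s_1$ and $p_j:=(i_j+1-\delta)\eps$. Let $e_j$ be a point of $\Gamma_l$ in the last window of block $i_j$, and let $e_0$ be a point of $\Gamma_l$ in $[s_1,s_1+\zeta]$. Use \eqref{add} in the second system, then \eqref{def} and the Lipschitz bound between $p_{j-1}$ and $(i_j+u_0)\eps$, and finally \eqref{add} in the first system. This gives
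\[d'_l(p_{j-1},p_j)\le C_*\,d_l\big(p_{j-1},(i_j+1)\eps\big)-3\eta\eps^\chi+\eps^2 .\]
We bound the distance on the right by following $\Gamma_l$ from $e_{j-1}$ to $e_j$ and crossing two windows. For $j\ge2$,
\[d'_l(p_{j-1},p_j)\le C_*\lambda_l([e_{j-1},e_j))-\eta\eps^\chi+\eps^2 .\]
For $j=1$ there is an extra term $C_*\omega_N(\zeta)$. The final segment, from $p_q$ to $t_1$, is bounded by the Lipschitz inequality alone. Summing and passing to the limit, we get
\[f'(t)-f'(s)\le C_*\lambda([s,t])-\eta\,\kappa_\infty([s,t]).\]

Now take $\eps^\chi w_r:=(1+\diam[t_r,\bar t_r])/a_N$. This bounds the $\lambda_l$-mass of a visited cell, so $\lambda\le\nu_\infty$. Let $C\ge\eta/C_*$ be a constant for which \eqref{harn} holds with these weights. Then Lemma \ref{comp} applies with
\[c_0=C_*-\eta/C,\qquad \nu=(\eta/C)\lambda,\qquad \kappa=\eta\,\kappa_\infty .\]
It gives $d'\le c_0d$, contrary to the minimality of $C_*$.

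Therefore $C_*C'_*=1$, and $d'=C_*d$. Taking expectations at $(0,1)$ gives $C_*=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thFree}.]
Take the approximations of Section \ref{sGeo} for all $N$, conditionally independent given $Z$. By Proposition \ref{uniq}, their rescaled distances between two dyadic times $s<t$ form a Cauchy sequence in probability. The limit $d(s,t)$ is the same for all $\mu$. Given $Z$, the terms of this sequence are independent, and their laws depend only on the increments of $Z$ on $[s,t]$. By Kolmogorov's zero--one law, $d(s,t)$ is a function of these increments.

Lemma \ref{arcs}(ii), together with the uniform integrability given by Lemma \ref{mom}, removes the rounding of $N$. It also extends the convergence to all fixed $s<t$. Positivity and the moment bounds come from Lemma \ref{mom}. For $u>0$,
\[a_{\lfloor uN\rfloor}/a_N\longrightarrow\E d(0,u)\in(0,\infty).\]
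So $a_N$ is regularly varying. Its index is $\chi$ because $a_N\asymp b_N$, and the scaling property follows.

Finally, let $\dd_\beta(s,t)$ be the lower limit of $d$ at dyadic pairs tending to $(s,t)$. By Lemma \ref{arcs}(ii), it agrees a.s.\ with $d$ at each fixed pair. Use a Skorokhod representation in which the dyadic distances and the moduli converge. Let $(s_N,t_N)\to(s,t)$. Let $s'<s$ (or $s'=0$ if $s=0$) and $t'>t$ be dyadic, and within $\delta$ of $s$ and $t$. Then
\[\liminf d_N(s_N,t_N)\ge d(s',t')-2\omega(2\delta).\]
This gives the lower bound in the definition of epi-convergence. A diagonal sequence of dyadic pairs gives the matching upper bound.
\end{proof}

\subsection{Finite loops}\label{sFinite}

\begin{proof}[Proof of Theorem \ref{thLoop}.]
Use Lemma \ref{code} and set $\Lambda(k):=k^\chi/a_k$. The two conditioned walks converge to independent normalized stable excursions \cite{Du}.

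Fix $\delta>0$ and put $i:=\lfloor\delta k\rfloor$. Under the conditioning, the steps of one walk with indices in $[i,k-i)$ have a density with respect to i.i.d.\ steps. This density is at most
\[\frac{\P(\tau_1>i)\,\sup_h\P(\tau_h=i+1)}{\P(\tau_1=k+1)} .\]
The law $\mu$ is aperiodic. By Kemperman's formula and the local limit theorem, the denominator is of order $1/(kx_k)$. Splitting the walk in two halves and using \eqref{low} gives $\sup_hh\,\P(L_{i+1}=-h)\le C$. So the numerator is $O(1/(kx_k))$, and the density is bounded by a constant $C_\delta$. The same bound passes to the increments of the excursions on $[\delta,1-\delta]$.

For $\delta<s<t<1-\delta$, we can therefore define $\dd^{\rm exc}_\beta(s,t)$ by applying the function given by Theorem \ref{thFree} to the increments of the excursions on $[s,t]$. It is a.s.\ positive and finite.

By Theorem \ref{thFree}, for every $\eta>0$ there is a bounded continuous function $\Phi$ of the paths on $[s,t]$ with the following property. In the i.i.d.\ model, with probability at least $1-\eta$ for large $k$, the distance $d_k(s,t)$ is within $\eta$ of $\Phi$ evaluated at the rescaled walks. The same holds for $\dd_\beta(s,t)$ and $\Phi(Z)$. Under the conditioning, the error probabilities are multiplied by at most $C_\delta^2$. This proves the joint convergence of the finite-dimensional distributions.

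The bounds on the moduli and Lemma \ref{arcs}(ii) transfer in the same way. Epi-convergence then follows as in the previous proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corOn}.]
The first assertion is Theorem \ref{thLoop} with $1/\beta=1-\arccos(n/2)/\pi$.

For the second, the law of the loop is invariant under even rotations. So $\gamma$ is covered by three segments, each distributed as a segment at distance of order $k$ from both $0$ and $2k$. By Lemma \ref{mom} and the density bound above, each of them has directed diameter $O(a_k)$ in probability. Every vertex of the ring lies on $\gamma$ or is adjacent to it, and consecutive vertices of $\gamma$ are joined by two edges of the ring. The bound on the diameter follows.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Be} J. Bertoin. \emph{L\'evy processes}. Cambridge University Press, 1996.
\bibitem{BGT} N. H. Bingham, C. M. Goldie and J. L. Teugels. \emph{Regular variation}. Cambridge University Press, 1989.
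\bibitem{BG} J. Borga and E. Gwynne. Directed distances in bipolar-oriented triangulations: exact exponents and scaling limits. arXiv:2510.26123.
\bibitem{BGW} J. Borga, E. Gwynne and Y. Wang. Directed distances in spanning-tree-decorated planar maps: exact exponent, scaling limit and universality. arXiv:2609.22514.
\bibitem{BBG} G. Borot, J. Bouttier and E. Guitter. A recursive approach to the $O(n)$ model on random maps via nested loops. \emph{J. Phys. A} 45 (2012), 045002.
\bibitem{Bu} T. Budd. The peeling process on random planar maps coupled to an $O(n)$ loop model (with an appendix by L. Chen). arXiv:1809.02012.
\bibitem{Bip} \emph{Busemann functions for directed distances in bipolar-oriented planar maps}, arXiv:2612.18914; \emph{Universality of directed distances in bipolar-oriented planar maps}, arXiv:2612.18916; \emph{Tightness of longest directed path distances in bipolar-oriented planar maps}, arXiv:2612.18917.
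\bibitem{CK14} N. Curien and I. Kortchemski. Random stable looptrees. \emph{Electron. J. Probab.} 19 (2014).
\bibitem{CK15} N. Curien and I. Kortchemski. Percolation on random triangulations and stable looptrees. \emph{Probab. Theory Related Fields} 163 (2015).
\bibitem{DMS} B. Duplantier, J. Miller and S. Sheffield. Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427 (2021).
\bibitem{Du} T. Duquesne. A limit theorem for the contour process of conditioned Galton--Watson trees. \emph{Ann. Probab.} 31 (2003).
\bibitem{GM} E. Gwynne and J. Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223 (2021).
\bibitem{Ko} I. Kortchemski. Random stable laminations of the disk. \emph{Ann. Probab.} 42 (2014).
\bibitem{OA} OpenAI. Metric-measure limits of subcritical FK and spanning-tree planar maps. Preprint, 2026.
\bibitem{Ri} L. Richier. Limits of the boundary of random planar maps. arXiv:1704.01950.
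\end{thebibliography}

\end{document}
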